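# The Andersen–Masbaum–Ueno conjecture in genus zero and one, and its reduction to closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andersen, Masbaum and Ueno proved that a pseudo-Anosov class of the four-holed sphere has infinite order in quantum representations of large level, and conjectured the same for all surfaces. We prove the SO(3) form of the conjecture for all surfaces of genus 0 or 1, and for all surface braids in every genus. In genus at least 2 we reduce it to closed surfaces. In genus 0 we also prove it for every SU(N) at all large levels. Finally, we give an exact trace formula for the stretch factor on any surface.

## 1. Introduction

Let $\Sigma_{g,n}$ be a compact oriented surface with negative Euler characteristic, and let $\mathrm{Mod}(\Sigma_{g,n})$ be its pure mapping class group. For odd $r$ and a labelling $a$ of the boundary, the SO(3) TQFT of [BHMV] gives a projective representation $\rho_{r,a}$. Boundary twists act by scalars, so we ignore them and treat boundary components as marked points when convenient.

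A mapping class has a pseudo-Anosov piece exactly when no positive power of it is a multitwist. Multitwists have images of finite order. The converse is the following conjecture, which we state in the form used in [D].

**AMU conjecture** [AMU]. *If $\phi$ has a pseudo-Anosov piece, then for every sufficiently large odd $r$, some $\rho_{r,a}(\phi)$ has infinite order.*

### Previous results

The conjecture was known in full for two surfaces carrying pseudo-Anosov maps: $\Sigma_{0,4}$ [AMU] and $\Sigma_{1,1}$ [S1]. See the 2026 account in [D]. On other surfaces it was known for special families:

- certain classes on holed spheres, detected by the homology of branched covers [EJ, S2];
- point-pushes along a figure eight [KS] and along "Euler-incompressible" loops [MS];
- monodromies of certain fibered links with exponentially growing Turaev–Viro invariants [DK1, KM, Ku];
- the derived subgroup of the Johnson kernel, at prime levels [D].

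Andersen [A] showed by a different criterion that the TQFT determines the Nielsen–Thurston type. Detcherry and Kalfagianni [DK2] estimate stretch factors using quantum intersection numbers.

### New results

**Theorem A.** *Let $\phi\in\mathrm{Mod}(\Sigma_{g,n})$ have a pseudo-Anosov piece. Suppose that $g\le1$, or that $g\geq2$ and the image of $\phi$ in $\mathrm{Mod}(\Sigma_{g,0})$ has no pseudo-Anosov piece. Then for every sufficiently large odd $r$, some $\rho_{r,a}(\phi)$ has infinite order.*

Trivial boundary labels give the representation of the closed surface, so Theorem A implies the following.

**Corollary.** *The AMU conjecture holds for all $\Sigma_{0,n}$ and all $\Sigma_{1,n}$. It holds for all pure surface braids in every genus. For $g\ge2$, the conjecture for $\Sigma_{g,0}$ implies the conjecture for every $\Sigma_{g,n}$.*

In two cases we also treat the SU(N) theories, with no parity condition on the level.

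**Theorem B.**

1. *Let $\phi\in\mathrm{Mod}(\Sigma_{0,n})$ have a pseudo-Anosov piece. There is $k_0$ such that, for every $N\ge2$ and a suitable labelling independent of $k$, the class $\phi$ has infinite order in the quantum SU(N) representation at every level $k\ge k_0$.*
2. *Let $g\ge2$, and let $w\in\pi_1(\Sigma_{g,0})$ be nontrivial and not a power of a simple loop. Then the point-push along $w$ has infinite order in the quantum SU(2) representation, with the adjoint label at the point, at all large levels.*

Part 2 proves the "AMU conjecture for surface groups" stated in [MS].

The next theorem addresses Question 1.1(2) of [AMU] on all surfaces, including closed ones. Write $t_e$ for the Dehn twist along a curve $e$, and $x_e$ for its curve operator. Let $h$ be the odd one of the integers $(r\pm1)/2$. Essential curves are neither null-homotopic nor boundary-parallel.

**Theorem C.** *Take the Kauffman parameter $A=e^{i\pi/r}$ and give every boundary component the colour $h-1$. Let $\rho_r$ be the resulting representation, on the space $V_r$. If $e,w$ are essential simple closed curves with $i(e,w)\ge1$, there is $C>0$ such that*
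$$\frac{|\operatorname{Tr}(\rho_r(t_e)^8x_w^2)|}{\dim V_r}\sim C\,r^{\,i(e,w)-1/2}.$$
*Consequently the stretch factor of any pseudo-Anosov class $\phi$ is*
$$\lambda(\phi)=\lim_{j\to\infty}\left(\lim_{r\to\infty}\frac{\log|\operatorname{Tr}(\rho_r(\phi^jt_e^8\phi^{-j})\,x_e^2)|}{\log r}\right)^{1/j}.$$

We do not settle the conjecture for closed surfaces of genus at least 2. Also, the labels in Theorem B(1) depend on $\phi$, whereas for $n=4$ the fundamental label suffices [AMU].

### Method

Forget marked points one at a time until the pseudo-Anosov piece disappears. Just before this happens, a power of $\phi$ is $\mathrm{Push}(w)\,\tau$ with $\tau$ a multitwist. We show that a trace exceeds the dimension, a criterion also used in [MS, DK1].

If $w$ misses the twisting curves, normalized traces converge to a constant term in the classical skein algebra. We bound it from below using D. Thurston's positivity theorem [T]. If $w$ crosses the twisting curves essentially, we show that the trace exceeds the dimension by a power of $r$. The leading coefficient is nonzero by positivity and the transcendence of $\pi$.

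## 2. TQFT conventions

Let $r$ be odd and let $A$ be a primitive $2r$-th root of unity. The *label* $a$ means the Jones–Wenzl colour $a-1$. The label set is $I_r=\{1,3,\dots,r-2\}$.

For a compact surface $S$ all of whose components have $\chi<0$, let $d(S)$ be the number of interior curves in a pants decomposition. Let $V(S,a)$ be the TQFT space with boundary labels $a$. We use the following standard facts from [BHMV].

**(F1)** Cutting along a curve decomposes the space as a direct sum over the labels of that curve. Disjoint unions give tensor products, and a boundary component labelled $1$ can be capped off. A pair of pants has dimension
$$\langle a,b,c\rangle=\begin{cases}1&\text{if }|a-b|<c<\min(a+b,\,2r-a-b),\\0&\text{otherwise.}\end{cases}$$

**(F2)** Banded tangles in $S\times[0,1]$ define operators satisfying the Kauffman relations. On the summand where a curve $e$ has label $a$,
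$$x_e=x(a):=-A^{2a}-A^{-2a},\qquad t_e=A^{a^2-1}.$$
A tangle disjoint from $e\times[0,1]$ preserves these summands and acts as on the cut surface.

**(F3)** The trace of a tangle is the invariant $Z(S,a;L)$ of its closure $L\subset S\times S^1$. In particular $Z(S,a;\emptyset)=\dim V(S,a)$.

**(F4)** Mapping classes act by operators defined up to scalars of modulus one, which preserve a nondegenerate Hermitian form. Their determinants therefore have modulus one, so an eigenvalue of modulus greater than one forces infinite projective order. The order is independent of the choice of $A$, by Galois conjugation.

If all boundary labels equal $h$, then (F1) gives
$$\dim V(S,h)\sim\operatorname{vol}(\Delta)\,(r/2)^{d(S)}.\tag{1}$$
Here $\Delta\subset[0,1]^{d(S)}$ is the rational polytope defined by the pants inequalities divided by $r$, with boundary values $1/2$. Its volume is positive because $(\frac12,\dots,\frac12)$ is an interior point. By (1), the volume does not depend on the pants decomposition. When $d(S)=0$ it is $1$.

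**The trace criterion.** Let $p$ be an interior point of $\Sigma$. Let $w$ be an immersed closed curve through $p$, and let $\tau$ be a multitwist supported away from $p$. Let $V^{(2)}$ be the space with boundary labels $h$ and two ordinary strand endpoints next to $p$. Let $W$ be the operator given by two parallel copies of the tangle $\{(w(t),t)\}$, with blackboard framing.

The Jones–Wenzl idempotent splits $V^{(2)}$ into the spaces with labels $1$ and $3$ at $p$. Up to unit scalars, $W\rho(\tau)$ acts on them as $\tau$ and as $\mathrm{Push}(w)\tau$ respectively. Hence:

> $(*)$ If $|\operatorname{Tr}(W\rho(\tau))|>\dim V^{(2)}$, then $\mathrm{Push}(w)\tau$ has an eigenvalue of modulus greater than one, with label $3$ at $p$.

## 3. Constant terms and positivity

Let $\mathrm{Sk}(S)$ be the Kauffman bracket skein algebra at $A=1$. It is commutative, and immersed multicurves define elements of it that are invariant under regular homotopy. A kink changes the sign, and a trivial circle equals $-2$.

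Define $T_k$ by $T_k(u+u^{-1})=u^k+u^{-k}$. A *bracelet* is a product $\prod_{i=1}^{\nu}T_{k_i}(c_i)$ with $\nu\geq0$ and $k_i\geq1$. Here the $c_i$ are disjoint, pairwise non-isotopic, non-contractible simple closed curves, possibly boundary-parallel. Bracelets form a $\mathbb Z$-basis of $\mathrm{Sk}(S)$. Call an element *positive* if its coefficients in this basis are nonnegative.

**Theorem** (D. Thurston [T, Theorems 1 and 2]). *Products of positive elements are positive. A diagram is positive if it has no null-homotopic component and no crossing that cuts off a null-homotopic loop.*

Define a linear form $\varepsilon$ on $\mathrm{Sk}(S)$ by sending a bracelet to $2^\nu$ if all its curves are boundary-parallel, and to $0$ otherwise. Thus $\varepsilon(cf)=2\varepsilon(f)$ for a boundary curve $c$. Discarding the bracelets that contain an essential curve, and using positivity, gives
$$\varepsilon(ff')\ge\varepsilon(f)\varepsilon(f')\qquad\text{for positive }f,f'.\tag{2}$$

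**Lemma 3.1.** *Let $w$ be a non-contractible closed curve in $S$ that is not homotopic to a power of a simple curve. Then $\sup_k\varepsilon([w^k]^2)=\infty$, where $[w^k]$ is the class of a diagram of the $k$-fold iterate.*

*Proof.* A diagram of $w$ with the fewest crossings has a positive class $f=\sum_{j=1}^Jn_jb_j$. Here $n_j\ge1$, and the bracelet $b_j$ has $\nu_j$ curves. Put $\Omega=\sum n_j2^{\nu_j}$.

We claim $\Omega\ge3$. Otherwise $f\in\{0,1,2\}$, or $f=T_k(c)$ for a simple curve $c$. A hyperbolic metric with geodesic boundary defines a ring homomorphism $\mathrm{Sk}(S)\to\mathbb R$, which sends a curve of geodesic length $\ell$ to $\pm2\cosh(\ell/2)$ (see [T, §1]). This excludes the constants. In the remaining case it gives $\ell(w)=k\ell(c)$ for all metrics. Letting $\ell(c)\to0$ contradicts the collar lemma, since sufficiently short closed geodesics are powers of simple ones.

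Next,
$$\varepsilon(b_j^{2i})\ge\binom{2i}{i}^{\nu_j}\ge\frac{2^{2i\nu_j}}{(2i+1)^{\nu_j}}.$$
Expand $f^{2m}$, keep the terms in which all exponents are even, and apply (2). The corresponding terms in the expansion of $\Omega^{2m}$ add up to the average of $(\sum\pm n_j2^{\nu_j})^{2m}$ over all signs. Therefore
$$\varepsilon(f^{2m})\ge2^{-J}(2m+1)^{-\sum\nu_j}\,9^m.$$

On the other hand, $[w^k]=\pm T_k(f)$, so $[w^k]^2=T_{2k}(f)+2$. If the numbers $\varepsilon([w^k]^2)$ were bounded above, the identity
$$f^{2m}=\binom{2m}{m}+\sum_{k=1}^m\binom{2m}{m-k}T_{2k}(f)$$
would give $\varepsilon(f^{2m})\le C4^m$, a contradiction. ∎

Let $\alpha$ be an immersed arc with endpoints on $\partial S$. Call it *essential* if it is not homotopic into $\partial S$ relative to its endpoints. Take two parallel copies of $\alpha$. At each end they can be joined by a short cap $s$, or by a long cap $l$ going the other way round the boundary circle. Let $f_\alpha\in\mathrm{Sk}(S)$ be the sum of the four resulting closed curves.

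**Lemma 3.2.** *If $\alpha_1,\dots,\alpha_m$ are essential, then $\varepsilon(f_{\alpha_1}\cdots f_{\alpha_m})\ge2^m$.*

*Proof.* We have $f_\alpha=-2+c_0+c_1+\gamma_\alpha$. Here $c_0,c_1$ are the boundary curves at the ends of $\alpha$, and $\gamma_\alpha$ is the curve with two long caps. Under $\varepsilon$ we may therefore replace each factor $f_\alpha$ by $2+\gamma_\alpha$. By (2), it suffices to show that $\gamma_\alpha$ is positive.

The class $\gamma_\alpha$ depends only on the homotopy class of $\alpha$, with endpoints allowed to slide, because a kink in $\alpha$ produces two kinks in $\gamma_\alpha$. So we may regard $S$ as a cusped hyperbolic surface with small cusp neighbourhoods removed, and take $\alpha$ to be a geodesic.

Lift $\alpha$ to the imaginary axis in $\mathbb H^2$. After rescaling, the stabilizers of its ends are generated by $P(z)=z+1$ and $P'(z)=z/(\mu z+1)$, with $\mu>0$. The element $PP'^{-1}$ has trace $2-\mu$ and is not elliptic, so $\mu\ge4$.

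By ping-pong, $P$ and $P'$ generate a free group under which the region $|\operatorname{Re}z|<\frac12$, $|\mu z\pm1|>1$ has disjoint translates. This region contains the imaginary axis. Hence in the cover $\mathbb H^2/\langle P,P'\rangle$, the arc $\alpha$ lifts to a simple arc between two distinct cusps, and $\gamma_\alpha$ lifts to a simple non-contractible closed curve. A crossing cutting off a null-homotopic loop would persist in this lift, so there is none. Thurston's theorem applies. ∎

## 4. Links in $S\times S^1$

The next lemma adapts the method of Marché and Santharoubane [MS] to labelled boundaries.

**Lemma 4.1.** *Let $L\subset S\times S^1$ be a banded link, and let $d=d(S)$.*

*(a) We have $|Z(S,a;L)|\le C_Lr^d$, uniformly in $r$, $A$ and $a$.*

*(b) Suppose that $S$ is connected, that $L$ has the blackboard framing of its projection $\bar L\subset S$, and that $L$ has even total winding number around $S^1$. Let $A=e^{i\pi\sigma/r}$, where $\gcd(\sigma,2r)=1$, $\sigma\to\infty$ and $\sigma/r\to0$. Then*
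$$Z(S,h;L)/\dim V(S,h)\longrightarrow\varepsilon(\bar L).$$

*Proof.* Apply the Kauffman relation at the double points of the projection. This preserves the parity of the winding number, and at $A=1$ it projects to the relation in $\mathrm{Sk}(S)$. So we may assume that $\bar L$ is embedded. We may also assume that it lies in annular neighbourhoods of the interior and boundary curves of a pants decomposition. Let $L_e$ be the part of $L$ near $e\times S^1$.

Let $v_a$ be the core of the solid torus with label $a$, extended to $a\in\mathbb Z$ by $v_{-a}=-v_a$. In the TQFT, $v_{r-a}=v_a$. Gluing along the tori $e\times S^1$ expresses $Z$ as
$$\sum_{b\in I_r^d}\ \prod_{\text{pants}}\langle\cdot,\cdot,\cdot\rangle.\tag{3}$$
Here the bracket is extended trilinearly to the $v$'s, and for each curve $e$ the operator $L_e$ is applied to one occurrence of its label.

Put $\Lambda v_a=v_{a+1}$ and $Uv_a=-A^{2a}v_a$, as formal operators on the index $a$. The fibre $z=\{\mathrm{pt}\}\times S^1$ acts as $\Lambda+\Lambda^{-1}$. A component parallel to $e$ that winds $q$ times around $S^1$ acts as
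$$A^q(\Lambda^qU+\Lambda^{-q}U^{-1}),$$
up to the convention for the sign of $q$ (see [FG]). The components with contractible projection lie in fibred solid tori and give a polynomial in $z$. By the same formula, modulo $A-1$ each contributes a factor $-T_{|q|}(z)$.

Thus $L_ev_a$ is a combination of boundedly many $v$'s with bounded coefficients. This proves (a).

For (b), we have $A\to1$, so up to an error $o(r^d)$ we may let $\Lambda$ and $U$ commute. On a boundary curve we may also set $U=1$, because $-A^{2h}\to1$.

Consider a term containing $U^j$, with $j\ne0$, on an interior curve $e$. Fix the other labels. As a function of $b_e$, the product of brackets takes values in $\{0,\pm1\}$ and has boundedly many jumps. Summing geometric series in $b_e$ gives $O(|A^{4j}-1|^{-1})=O(r/\sigma)$. So this term contributes $o(r^d)$.

What remains on each curve is a Laurent polynomial invariant under $\Lambda\mapsto\Lambda^{-1}$, that is, a polynomial in $z$. All fibres are isotopic, so
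$$Z(S,h;L)=Z(S,h;P(z))+o(r^d)$$
for a polynomial $P$. It is even, by the winding hypothesis. Setting $\Lambda=1$ shows that $P(2)=\varepsilon(\bar L)$.

Finally, place all the fibres on one torus. Then $P(z)$ shifts one label by bounded even amounts. Such a shift changes only $o(r^d)$ terms of (3). Hence $Z(S,h;P(z))=P(2)\dim V(S,h)+o(r^d)$, and (b) follows from (1). ∎

## 5. An identity in the annulus

Let $\mathcal O\subset\mathbb Q(A)$ be the ring of functions regular at $A=1$. Let $\mathcal A$ be the skein module over $\mathcal O$ of the thickened annulus, with $2m$ endpoints on each boundary circle. It is free on the crossingless diagrams without contractible loops.

Let $\mathcal A_0$ be the span of the diagrams with no strand joining the two boundary circles. Let $\mathbf 1$ be the diagram of $2m$ radial strands. The core curve $x$ can be stacked above or below a tangle. A crossing change produces a factor $A-A^{-1}$, so
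$$\operatorname{ad}(y)=\frac{xy-yx}{A-A^{-1}}$$
is a well-defined endomorphism of $\mathcal A$. It commutes with multiplication by $x$. Put
$$D_m(x)=\prod_{j=1}^m\big(x^2-(A^{2j}+A^{-2j})^2\big).$$

Group the strands into $m$ adjacent pairs. For the $j$-th pair, define at $A=1$
$$B_j=2(s,s)+x(s,l)+x(l,s)+2(l,l),\tag{4}$$
where the two entries specify a short or long cap on the inner and outer circles. Let $B\in\mathcal A_0$ be a lift of the superposition $B_1\cdots B_m$.

**Lemma 5.1.** *There are $Y',Y''\in\mathcal A_0$ such that*
$$D_m(x)\mathbf 1\equiv2^{-m}\binom{2m}{m}B+(x^2-4)Y'+(A-1)Y''\pmod{\operatorname{ad}\mathcal A}.$$

*Proof.* Filter $\mathcal A$ by the number $t$ of through strands. For $t>0$, the graded piece is a free $\mathcal O[\omega^{\pm1}]$-module, where $\omega$ rotates the through strands by one step. Only two smoothings of the crossings with the core keep all $t$ through strands. So on this piece $x$ acts on the left and on the right as
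$$A^t\omega+A^{-t}\omega^{-1}\qquad\text{and}\qquad A^{-t}\omega+A^t\omega^{-1}.$$
Thus $\operatorname{ad}$ acts as a unit of $\mathcal O$ times $\omega-\omega^{-1}$. Moreover
$$x^2-(A^t+A^{-t})^2=A^{2t}(\omega^2-1)+A^{-2t}(\omega^{-2}-1)$$
is a multiple of $\omega-\omega^{-1}$. Descending through $t=2m,\dots,4,2$, we obtain $Y\in\mathcal A_0$ with $D_m(x)\mathbf 1\equiv Y$ modulo $\operatorname{ad}\mathcal A$.

It remains to identify $Y$ at $A=1$, so set $A=1$ from now on. Both $\operatorname{ad}$ and $x^2-4$ are injective on every graded piece with $t>0$. Also $\operatorname{ad}$ vanishes on $\mathcal A_0$. Hence
$$\ker\operatorname{ad}=\mathcal A_0,\qquad\operatorname{ad}\mathcal A\cap\mathcal A_0=0,\qquad(x^2-4)\mathcal A\cap\mathcal A_0=(x^2-4)\mathcal A_0.\tag{5}$$

Let $\omega_i$ denote winding the $i$-th strand once around the annulus. Resolving its crossing with the core gives $\omega_i+\omega_i^{-1}=x$. Put $X_i=\omega_i-\omega_i^{-1}$. Superposition defines a $\mathbb Q[x]$-linear map to $\mathcal A$ from the ring
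$$R=\mathbb Q[x][X_1,\dots,X_{2m}]\big/\big(X_i^2-(x^2-4)\big).$$
Changing the $2m$ crossings with the core one at a time shows that $\operatorname{ad}$ corresponds to multiplication by $X=\sum X_i$. Consider
$$\Theta=\prod_{j=1}^m\big(4j^2(x^2-4)-X^2\big).$$
The ring $R$ is free over $\mathbb Q[x]$. After adjoining and inverting $\sqrt{x^2-4}$, it splits into factors in which $X=2j\sqrt{x^2-4}$ with $|j|\le m$. Hence $X\Theta=0$, and the image of $\Theta$ lies in $\mathcal A_0$. Also $\Theta\equiv4^m(m!)^2(x^2-4)^m$ modulo $X$. By (5), the image of $\Theta$ is $4^m(m!)^2Y$.

For a pair of strands,
$$\tfrac12(x^2-4-X_1X_2)=\omega_1\omega_2^{-1}+\omega_1^{-1}\omega_2-2.$$
Each of the two diagrams on the right has two crossings, one in the short gap and one in the long gap. Writing $E_s=(s,s)$ and $E_l=(l,l)$, they equal $(1+E_s)(1+E_l)$ and $(1+E_l)(1+E_s)$, where annuli are composed radially. The right side therefore equals $B_1$.

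Modulo $x^2-4$ we have $X_i^2=0$, so
$$\Theta\equiv(-1)^m(2m)!\,X_1\cdots X_{2m}\equiv2^m(2m)!\,B_1\cdots B_m.$$
The last equality in (5) completes the proof. ∎

## 6. Growth of twisted traces

Let $\Sigma$ be connected, with all boundary labels $h$, and put $d=d(\Sigma)$. Let $E$ be a nonempty set of disjoint, pairwise non-isotopic essential curves. Let
$$\tau=\prod_{e\in E}t_e^{k_e},\qquad k_e\in8\mathbb Z\setminus\{0\}.$$
Let $S$ be the complement of annuli supporting these twists, and put $d_0=d(S)=d-|E|$.

Let $w$ be an immersed closed curve that crosses the annulus of $e$ radially $m_e\ge1$ times. Assume that every arc of $w\cap S$ is essential. Let $W$ be either the doubled push operator of §2, with $p\in w\cap S$, or the operator of two parallel copies of $w$ in $\Sigma\times[0,1]$.

**Proposition 6.1.** *For $A=e^{i\pi/r}$, there is $C>0$ such that*
$$|\operatorname{Tr}(W\rho(\tau))|\sim Cr^M,\qquad M=d+\sum_{e\in E}\big(m_e-\tfrac12\big).$$

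*Proof.*

**Step 1: interpolate the twist.** Fix $e$, and write $k=k_e$ and $m=m_e$. Dropping a unit scalar, the twist acts on the label $a$ by $A^{ka^2}$. Write
$$a=\theta r+y,\qquad\theta\in\{0,\tfrac12,1\},\quad|y|\le r/4.$$
Since $8\mid k$, we have $A^{ka^2}=e^{i\pi ky^2/r}$. Put
$$\xi=r\big(4-x(a)^2\big)=4r\sin^2(2\pi y/r)\ \ge\ 64y^2/r.$$
Then $A^{ka^2}=G_r(\xi)$, where
$$G_r(\xi)=\exp\Big(\frac{ikr}{4\pi}\arcsin^2\sqrt{\frac{\xi}{4r}}\Big).$$
This function is holomorphic for $|\xi|<4r$. It converges to $e^{ik\xi/16\pi}$ uniformly on compact subsets of $\mathbb C$.

We also have $D_m(x(a))=r^{-m}\prod_{j=1}^m(\xi_j-\xi)$, where $\xi_j=4r\sin^2(2\pi j/r)\to0$. Let $J_r$ be the polynomial of degree less than $m$ interpolating $G_r$ at the $\xi_j$. Set $Q_r=(G_r-J_r)/\prod_j(\xi_j-\xi)$. Then
$$A^{ka^2}=J_r\big(r(4-x(a)^2)\big)+r^mQ_r(\xi)\,D_m(x(a)).\tag{6}$$

By Cauchy's formula, $J_r$ converges to the Taylor polynomial $J$ of degree $m-1$ of $e^{ik\xi/16\pi}$. Likewise $Q_r$ converges locally uniformly to
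$$Q(\xi)=\frac{e^{ik\xi/16\pi}-J(\xi)}{(-\xi)^m}.$$
In particular, the first term of (6) is a polynomial in $x(a)$ of bounded degree, with coefficients $O(r^{m-1})$. Since $|G_r|=1$ on $[0,4r]$, we also have $|Q_r(\xi)|\le C/(1+\xi)$ there. Consequently
$$\sum_{a\in I_r}|Q_r(\xi)|=O(\sqrt r),\qquad\sum_{a\in I_r}|(x(a)^2-4)\,Q_r(\xi)|=O(1).\tag{7}$$

If $y/\sqrt r\to v$, then $\xi\to16\pi^2v^2$. Integrating by parts $m$ times reduces the next integral to a Fresnel integral:
$$\int_{\mathbb R}Q(16\pi^2v^2)\,dv=(-16\pi^2)^{-m}\,\Gamma(\tfrac12-m)\,(-i\pi k)^{m-1/2}\ne0.\tag{8}$$

**Step 2: cut the surface.** Substitute (6) for every $e$ and expand the trace. The terms are indexed by the set $E'\subset E$ of curves at which the second summand is chosen. Write $Q_{e,r}(a_e)$ for the corresponding value of $Q_r$.

For $e\in E'$, apply Lemma 5.1 to the $2m_e$ strands of $W$ in that annulus. Elements of $\operatorname{ad}\mathcal A$ contribute zero, because the trace is cyclic and $x_e$ commutes with all functions of the labels. The remaining tangles miss $e$.

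The term is therefore a sum, over $(a_e)_{e\in E'}$, of $\prod_{e\in E'}r^{m_e}Q_{e,r}(a_e)$ times a combination of invariants of finitely many fixed links. These links lie in $(\Sigma\text{ cut along }E')\times S^1$, and the coefficients are $O(\prod_{e\notin E'}r^{m_e-1})$. By Lemma 4.1(a) and (7), the term is
$$O\Big(r^{d-|E'|}\prod_{e\in E'}r^{m_e+1/2}\prod_{e\notin E'}r^{m_e-1}\Big)=O\big(r^{M-|E\setminus E'|/2}\big).$$
So only $E'=E$ matters. By (7), within that term we may also discard anything carrying a factor $x_e^2-4$ or $A-1$. Thus only the insertions $B$ remain.

After inserting them, each link consists of the doubled arcs of $w\cap S$, closed up by caps. Each such closed curve has winding number zero around $S^1$. Crossing changes, which cost a factor $A-A^{-1}$, therefore move the link into $S\times[0,1]$ without changing its projection.

Let $F(x)\in\mathrm{Sk}(S)[x_e:e\in E]$ be the resulting element at $A=1$, where the $x$ in (4) is treated as the variable $x_e$. Expand $F$ in simple multicurves, let these act by curve operators, and put
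$$\Phi_r(a)=(r/2)^{-d_0}\operatorname{Tr}\big(F(x(a))\mid V(S,a)\big).$$
Here $a=(a_e)$, and the original boundary components keep the label $h$. The function $\Phi_r$ is uniformly bounded. We have shown that, up to a unit scalar,
$$\operatorname{Tr}(W\rho(\tau))=\kappa\,r^{d_0+\sum m_e}\sum_{a\in I_r^E}\Phi_r(a)\prod_eQ_{e,r}(a_e)+o(r^M),\tag{9}$$
with a constant $\kappa>0$.

**Step 3: if $a/r\to(\frac12,\dots,\frac12)$, then $\Phi_r(a)$ has a nonzero limit.** All boundary curve operators of $S$ tend to $2$. At $x=2$, expression (4) factors as $2(s+l,\,s+l)$. Hence $F$ tends to
$$F_0=2^{\sum m_e}\prod_\alpha f_\alpha,$$
where $\alpha$ runs over the arcs of $w\cap S$. Lemma 3.2 gives $\varepsilon(F_0)>0$.

Expand $F_0$ in bracelets, and compute each trace in a pants decomposition containing that bracelet. By Riemann summation, its normalized trace tends to
$$2^{\nu'}\int_\Delta\prod_i\big(\pm2\cos2\pi k_i\beta_i\big)\,d\beta.$$
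Here $\nu'$ counts the boundary-parallel curves of the bracelet, and the product runs over its essential curves.

If there are no essential curves, this equals $2^{\nu'}\operatorname{vol}\Delta$. Otherwise it is an integer combination of integrals $\int_\Delta e^{2\pi i\,\mathbf k\cdot\beta}d\beta$, with $\mathbf k$ a nonzero integer vector. Since $\Delta$ is rational, the push-forward of its Lebesgue measure under $\mathbf k\cdot\beta$ has a piecewise polynomial density, with rational coefficients and rational break points. Integration by parts shows that such an integral lies in $\pi^{-1}\overline{\mathbb Q}[\pi^{-1}]$.

The limit $\Phi$ of $\Phi_r(a)$ therefore satisfies
$$\Phi\in\varepsilon(F_0)\operatorname{vol}\Delta+\pi^{-1}\overline{\mathbb Q}[\pi^{-1}].$$
The first term is a positive rational number. Since $\pi$ is transcendental, $\Phi\neq0$.

**Step 4: if $a_e/r\to0$ or $1$ for some $e$, then $\Phi_r(a)\to0$.** Choose one side of $e$, and let $S_1$ be the component of $S$ on that side. In any pants decomposition, the other two labels $b,c$ of the adjacent pair of pants satisfy
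$$|b-c|<a_e,\qquad|b+c-r|<r-a_e.$$
These inequalities give $\dim V(S_1)=o(r^{d(S_1)})$, which proves the claim, except in two cases:

- $S_1$ is a pair of pants;
- $S_1$ is a one-holed torus and $a_e/r\to0$.

In the first case we may assume that the space is nonzero. Along a subsequence, the three boundary operators then tend to $(-2,x',x')$ for some $x'$. In the second case, the normalized trace of $e^i\gamma^j$, for any essential curve $\gamma$, tends to $(-2)^i\int_0^1(-2\cos2\pi\beta)^jd\beta$.

In both cases the limiting functional on $\mathrm{Sk}(S_1)$ factors through the skein algebra of the surface obtained by capping this side of $e$ with a disc. Now $x_e\to-2$, and at $x=-2$ expression (4) is $2(s-l,\,s-l)$. After capping, $s$ and $l$ are isotopic. Since $m_e\ge1$, the limiting functional kills $F$.

**Step 5: conclusion.** Split the sum in (9) according to $\theta\in\{0,\frac12,1\}^E$, and write $a_e=\theta_er+\sqrt r\,v_e$. The summand is bounded by $C\prod_e(1+v_e^2)^{-1}$, and the mesh in each $v_e$ is $2/\sqrt r$. By dominated convergence and Steps 3 and 4,
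$$(2/\sqrt r)^{|E|}\sum_a\Phi_r(a)\prod_eQ_{e,r}(a_e)\longrightarrow\Phi\prod_e\int_{\mathbb R}Q_e(16\pi^2v^2)\,dv.$$
The limit is nonzero by (8). Since $d_0+\sum m_e+|E|/2=M$, the proposition follows. ∎

## 7. Proofs of the theorems

**Proposition 7.1.** *Let $\chi(\Sigma)<0$, and let $p$ be an interior point. Suppose that $\phi\in\mathrm{Mod}(\Sigma,p)$ has a pseudo-Anosov piece but its image in $\mathrm{Mod}(\Sigma)$ has none. Give $\partial\Sigma$ the labels $h$ and $p$ the label $3$. Then for every large odd $r$ there is a primitive $2r$-th root of unity $A$ at which $\rho(\phi)$ has an eigenvalue of modulus greater than one.*

*Proof.* We may replace $\phi$ by a power. By the Birman exact sequence [FM], we may then write $\phi=\mathrm{Push}(w)\tau$. Here $\tau$ is a possibly trivial multitwist, with exponents divisible by $8$, supported in annuli missing $p$.

Allow $p$ to move outside the annuli, conjugating $\phi$ accordingly. Choose $p$ and $w$ so that the number of passages of $w$ through the annuli is minimal. If this number is positive, we claim that every arc of the closed curve $w$ outside the annuli is essential.

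An inessential arc lies between two distinct passages through one annulus, in opposite directions. If the arc does not contain $p$, a homotopy of $w$ removes both passages, contradicting minimality. If it contains $p$, choose a point $p'$ on another arc. Split $w$ into paths $w_1$ from $p$ to $p'$ and $w_2$ from $p'$ to $p$. Writing $P_u$ for the push along a path $u$, the class $\phi=P_{w_2}P_{w_1}\tau$ is conjugate to
$$P_{w_1}\tau P_{w_2}=P_{w_1}P_{\tau(w_2)}\tau.$$
The new loop is based at $p'$. It has the same number of passages and the same arcs outside the annuli, so we are in the previous case. This proves the claim.

After a homotopy, $w$ is immersed and its passages are radial. Cut $\Sigma$ along the twisting curves that $w$ does not cross, and give them the label $h$. This selects an invariant summand. The components not containing $w$ contribute nonzero tensor factors, by (1), on which $\phi$ acts by unit scalars. So we may replace $\Sigma$ by the component containing $w$, and assume that $w$ crosses every twisting curve. Put $d=d(\Sigma)$. Lemma 4.1(a), applied to two fibres, gives $\dim V^{(2)}=O(r^d)$.

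*Case 1: some twisting curve remains.* Proposition 6.1 applies and has $M>d$. Now use $(*)$.

*Case 2: no twisting curve remains.* The curve $w$ is not homotopic in this component to a power of a simple curve, since otherwise $\phi$ would be a multitwist.

For large $r$, choose a prime $\sigma\in(\sqrt r,4\sqrt r)$ not dividing $r$. This is possible because Bertrand's postulate gives two primes in that interval, and at most one of them divides $r$. Take $A=e^{i\pi\sigma/r}$, and let $W_k$ be the doubled push operator of $w^k$. By Lemma 4.1(b),
$$\operatorname{Tr}W_k/\dim V(\Sigma,h)\longrightarrow\varepsilon([w^k]^2).$$
The ratio $\dim V^{(2)}/\dim V(\Sigma,h)$ is bounded. By Lemma 3.1, we can fix $k$ so that the limit exceeds this bound. Then $(*)$ applies to $\phi^k$ for all large $r$. ∎

**Proof of Theorem A.** If $g=1$ and the image of $\phi$ in $\mathrm{Mod}(\Sigma_{1,1})$ is pseudo-Anosov, label the other boundary components trivially. Then apply Santharoubane's theorem [S1], which is the conjecture for $\Sigma_{1,1}$.

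In all other cases, forget marked points one at a time. Stop at $\Sigma_{0,3}$, $\Sigma_{1,1}$ or $\Sigma_{g,0}$, according as $g=0$, $g=1$ or $g\ge2$. The final image has no pseudo-Anosov piece. So some step satisfies the hypotheses of Proposition 7.1. Give the points forgotten before that step the trivial label, and apply the proposition and (F4). ∎

**Proof of Theorem B(1).** We use continuity in $A$, as in [AMU]. The preceding proof gives an odd $r_0$, a root $A_0$ and colours $c_1,\dots,c_n$ for which $\phi$ has an eigenvalue of modulus greater than one. Fix these colours.

Represent $\phi$ by a pure braid on the first $n-1$ points, and replace its $i$-th strand by $c_i$ parallel strands. Put $m=c_1+\dots+c_{n-1}$. The cabled braid acts on the standard Temperley–Lieb module with $m$ points and $c_n$ through strands by a matrix $H(A)$ over $\mathbb Z[A^{\pm1}]$.

This matrix commutes with the product $\Pi(A)$ of the $n-1$ Jones–Wenzl idempotents, whose entries are continuous near $A_0$. The TQFT space at $A_0$ is a quotient of the image of $\Pi(A_0)$. So $H(A)\Pi(A)$ has spectral radius greater than one at $A_0$, and hence on an open arc of the unit circle.

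For SU(N), label the first $n-1$ points by the one-row Young diagrams $(c_i)$. Label the last point by the dual of
$$\mu=\big(\tfrac{m+c_n}2,\tfrac{m-c_n}2\big).$$
For $k\geq m$, the TQFT space is the image of the product of the $q$-symmetrizers in the irreducible Hecke module of shape $\mu$. Here $q$ is a primitive $(k+N)$-th root of unity [W, B]. Up to rescaling the braid generators, a two-row Hecke module is the standard Temperley–Lieb module, with $q=A^{\pm4}$. Under this identification the $q$-symmetrizers are the Jones–Wenzl idempotents.

So $\phi$ acts projectively as $H(A)$ on the image of $\Pi(A)$. Its determinant there has modulus one, since $\phi$ is a product of Dehn twists and their inverses. Primitive roots of unity equidistribute as their order grows. Thus, once $k$ is large, our arc contains an $A$ for which $A^4$ has order $k+N$, whatever $N$ is. The projective order is infinite at that root, and hence at all its Galois conjugates. ∎

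**Proof of Theorem B(2).** In the SU(2) theory at level $r-2$, the parameter $A$ is a primitive $4r$-th root of unity and the labels are $1,\dots,r-1$. The bracket $\langle a,b,c\rangle$ has the additional condition that $a+b+c$ is odd. The relation $v_{r-a}=v_a$ is replaced by $v_{2r-a}=-v_a$.

For a closed surface the dimension is still comparable to $r^d$. The proof of Lemma 4.1 applies with $A=e^{i\pi\sigma/2r}$: the geometric series are summed separately over each parity class, and the even shifts in the last step preserve the parity condition. Case 2 of Proposition 7.1 now applies for every large $r$. ∎

**Proof of Theorem C.** Put $w$ in minimal position with respect to $e$. There are no bigons, so its arcs in the cut surface are essential. Apply Proposition 6.1 with $\tau=t_e^8$ and $W=x_w^2$, and divide by (1). This gives the first formula.

For large $j$, the inner limit in the second formula is therefore $d+i(\phi^je,e)-\frac12$. Since $i(\phi^je,e)^{1/j}\to\lambda(\phi)$ [FM, Chapter 14], the second formula follows. ∎

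## References

[A] J. E. Andersen, *The Nielsen–Thurston classification of mapping classes is determined by TQFT*, J. Math. Kyoto Univ. 48 (2008).

[AMU] J. E. Andersen, G. Masbaum, K. Ueno, *Topological quantum field theory and the Nielsen–Thurston classification of M(0,4)*, Math. Proc. Cambridge Philos. Soc. 141 (2006).

[B] C. Blanchet, *Hecke algebras, modular categories and 3-manifolds quantum invariants*, Topology 39 (2000).

[BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).

[D] R. Detcherry, *The Andersen–Masbaum–Ueno conjecture for the derived subgroup of the Johnson kernel*, arXiv:2603.29397.

[DK1] R. Detcherry, E. Kalfagianni, *Quantum representations and monodromies of fibered links*, arXiv:1711.03251.

[DK2] R. Detcherry, E. Kalfagianni, *Pants complex, TQFT and hyperbolic geometry*, arXiv:2111.14415.

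[EJ] J. K. Egsgaard, S. F. Jørgensen, *The homological content of the Jones representations at q = −1*, arXiv:1402.6059.

[FG] C. Frohman, R. Gelca, *Skein modules and the noncommutative torus*, Trans. Amer. Math. Soc. 352 (2000).

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[KM] E. Kalfagianni, J. M. Melby, *Constructions of q-hyperbolic knots*, arXiv:2304.00682.

[KS] T. Koberda, R. Santharoubane, *Quotients of surface groups and homology of finite covers via quantum representations*, arXiv:1510.00677.

[Ku] S. Kumar, *Fundamental shadow links realized as links in S³*, arXiv:2005.11447.

[MS] J. Marché, R. Santharoubane, *Asymptotics of quantum representations of surface groups*, arXiv:1607.00664.

[S1] R. Santharoubane, *Limits of the quantum SO(3) representations for the one-holed torus*, arXiv:1202.1813.

[S2] R. Santharoubane, *Action of M(0,2n) on some kernel spaces coming from SU(2)-TQFT*, J. London Math. Soc. 95 (2017).

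[T] D. P. Thurston, *A positive basis for surface skein algebras*, Proc. Natl. Acad. Sci. USA 111 (2014); arXiv:1310.1959.

[W] H. Wenzl, *Hecke algebras of type Aₙ and subfactors*, Invent. Math. 92 (1988).
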